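\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools,esint,hyperref,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\e}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Singular minimizers of nonlocal perimeters]{Affine transformations of homogeneous kernels\\ and singular minimizers of nonlocal perimeters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that minimizers of nonlocal perimeters can be singular already in dimension four. For every $s\in(0,1)$ we construct a real analytic, uniformly elliptic, homogeneous kernel of order $s$ in $\R^4$ for which the cone $\{x_1^2+x_2^2+x_3^2>x_4^2\}$ is a minimizer. The kernel is an average of affine transformations of the isotropic one.

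For the isotropic fractional perimeter, we show that the Simons cone is a minimizer for all $s\in(0,1)$ when the dimension is large, and in every even dimension $n\ge8$ when $s$ is close to $1$. In the latter range the dimension $8$ is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Singularities of nonlocal minimal surfaces}
A basic question about any perimeter functional is whether its minimizers can be singular, and in which dimensions. For the classical perimeter, singularities first occur in $\R^8$, where the Simons cone is a minimizer \cite{BDGG}. For anisotropic elliptic integrands they occur in $\R^4$, see \cite{Morgan,MY}. Here we address this question for nonlocal perimeters.

Let $s\in(0,1)$. We call $K:\R^n\setminus\{0\}\to(0,+\infty)$ an \emph{admissible kernel} if it is smooth, even and homogeneous of degree $-n-s$. Such a kernel is bounded above and below by multiples of the isotropic kernel $|w|^{-n-s}$. Given a ball $B$ centered at the origin and a measurable set $F$, we put
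\[
P_K(F;B):=\frac12\iint_{(\R^n\times\R^n)\setminus(B^c\times B^c)}|\chi_F(x)-\chi_F(y)|\,K(x-y)\,dx\,dy .
\]
A set $E$ is a \emph{minimizer} of $P_K$ if, for every such ball, $P_K(E;B)$ is finite and
\begin{equation}\label{min}
P_K(E;B)\le P_K(F;B)\qquad\mbox{whenever } F\setminus B=E\setminus B.
\end{equation}
For the isotropic kernel we write $P_s$. This is the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}. Anisotropic versions were studied in \cite{Ludwig,CSV}.

Several results rule out singularities. In the plane, minimizing cones of $P_s$ are flat \cite{SV}, and minimizers of $P_K$ in the whole plane are half-planes for every admissible kernel \cite{CSV}. For $s$ close to $1$, minimizers of $P_s$ are smooth when $n\le7$ \cite{CV}. For the flatness of stable cones in $\R^3$ and $\R^4$ in this range, see \cite{CCS,CDSV}.

In the opposite direction, D\'avila, del Pino and Wei \cite{DDW} found Lawson cones with zero nonlocal mean curvature, and proved that they are stable in $\R^7$ for small $s$. Felipe-Navarro and Sanz-Perela \cite{FS} proved that the Simons cone is stable for every $s$ in even dimensions $n\ge14$. Stability does not imply \eqref{min}, and we are not aware of an earlier example of a singular minimizer for any admissible kernel.

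\subsection{A singular minimizer in dimension four (from directions to kernels)}
The last step of our construction uses the affinely transformed kernels of Arcoya, Dipierro, Proietti Lippi, Sportelli and Valdinoci \cite{ADPSV}. They compose a homogeneous kernel with a matrix $M$ and reverse the usual order of things: the desired directional behavior of the operator is prescribed first, and $M$ is then chosen to produce it. In their case the prescribed object is the coefficient matrix of the limit operator as $s\nearrow1$.

We keep $s$ fixed and prescribe more. We first find a singular measure on the set of jump directions for which a given cone is a minimizer. We then approximate this measure by kernels of the form
\begin{equation}\label{affine}
K(w)=\int \frac{d\varpi(M)}{|Mw|^{n+s}},
\end{equation}
where $\varpi$ is a finite positive measure with compact support in $GL(n)$. These kernels are admissible and real analytic. The average is essential, since a single matrix gives back $P_s$ after a linear change of variables.

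\begin{theorem}\label{main1}
Let $s\in(0,1)$ and $n\ge4$. Then there exists a kernel $K$ of the form \eqref{affine} such that
\[
E:=\{x\in\R^n:\ x_1^2+x_2^2+x_3^2>x_4^2\}
\]
is a minimizer of $P_K$. The inequality in \eqref{min} is strict unless $|E\Delta F|=0$.
\end{theorem}

The singular set of $\partial E$ has dimension $n-4$. By \cite{CSV}, the only dimension in which the existence of a singular minimizing cone for some admissible kernel remains undecided is $n=3$.

The example has no classical counterpart. The nonzero principal curvatures of $\partial E$ have the same sign, so this cone is not even stationary for a classical elliptic integrand. In the nonlocal setting, the curvature of each of the two sheets of $\partial E$ is balanced by the attraction of the other one.

\subsection{Back to the isotropic kernel}
Let now $n=2m$, and consider the Simons cone
\[
\mathcal C_m:=\{(x_1,x_2)\in\R^m\times\R^m:\ |x_1|>|x_2|\}.
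\]
In high dimension the isotropic kernel concentrates by itself near the directions $|w_1|=|w_2|$, and no modification of the kernel is needed.

\begin{theorem}\label{main2}
There exists $m_0\in\mathbb N$ such that $\mathcal C_m$ is a minimizer of $P_s$ for every $m\ge m_0$ and every $s\in(0,1)$.
\end{theorem}

The lower dimensions can be reached through the limit $s\nearrow1$. As in \cite{ADPSV}, the passage between the nonlocal and the classical problem rests on estimates that are uniform in $s$.

\begin{theorem}\label{main3}
There exists $s_0\in(0,1)$ such that $\mathcal C_m$ is a minimizer of $P_s$ for every $m\ge4$ and every $s\in(s_0,1)$.
\end{theorem}

By \cite[Theorem 10.1]{CRS}, if $E$ minimizes $P_s$ in $\R^n$, then $E\times\R$ minimizes $P_s$ in $\R^{n+1}$. Together with the regularity theorem of \cite{CV} recalled above, this gives:

\begin{corollary}
If $s$ is sufficiently close to $1$, then $P_s$ has singular minimizers in $\R^n$ if and only if $n\ge8$. For every $s\in(0,1)$, it has singular minimizers in $\R^n$ for all $n\ge2m_0$.
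\end{corollary}

We do not estimate $m_0$ or $s_0$, and we do not decide whether $\mathcal C_4$ is a minimizer for all $s$.

All the proofs use nonlocal calibrations, which are due to Cabr\'e \cite{Cabre} and Pagliari \cite{Pagliari}. We use them in the one-sided form familiar from the classical argument of De Philippis and Paolini \cite{DP}. In Theorems \ref{main1} and \ref{main2} the calibration is not defined through a foliation: the rule that orders two points depends on the pair. This freedom allows us to move nonlocal curvature from the regions where it is in excess to those where it has the wrong sign.

\medskip

Section \ref{secCal} contains the calibration inequality. In Section \ref{secFour} we design the kernel and prove Theorem \ref{main1}. Theorems \ref{main2} and \ref{main3} are proved in Sections \ref{secHigh} and \ref{secLim}. A technical convergence result is postponed to Appendix \ref{app}.

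\section{The calibration inequality}\label{secCal}

It is convenient to work on a $\sigma$-finite measure space $(X,dx)$. Let $\mathcal K\ge0$ be a symmetric measurable kernel on $X\times X$, let $B\subset X$ be measurable, and set
\[
\mathcal E(u):=\frac12\iint_{(X\times X)\setminus(B^c\times B^c)}|u(x)-u(y)|\,\mathcal K(x,y)\,dx\,dy.
\]
A \emph{calibration} of $E\subset X$ is a measurable function $\zeta:X\times X\to[-1,1]$ such that, almost everywhere,
\[
\zeta(x,y)=-\zeta(y,x)\qquad\mbox{and}\qquad \zeta=1\ \mbox{ on } E^c\times E.
\]

\begin{lemma}\label{lemCal}
Let $\zeta$ be a calibration of $E$. Let $\mathcal K_\varrho\ge0$ be symmetric kernels, integrable on $B\times X$, which increase to $\mathcal K$ as $\varrho\searrow0$. Put $h_\varrho(x):=\int_X\zeta(x,y)\mathcal K_\varrho(x,y)\,dy$.

If $\mathcal E(\chi_E)<+\infty$, then, for every measurable $u:X\to[0,1]$ with $u=\chi_E$ outside $B$,
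\[
\mathcal E(u)\ge\mathcal E(\chi_E)+\liminf_{\varrho\searrow0}\int_B(\chi_E-u)\,h_\varrho\,dx .
\]
\end{lemma}

\begin{proof}
We have $|u(y)-u(x)|\ge\zeta(x,y)(u(y)-u(x))$, with equality for $u=\chi_E$. Let $\mathcal E_\varrho$ be the energy associated with $\mathcal K_\varrho$, and let $v:=u-\chi_E$. By antisymmetry,
\[
\mathcal E_\varrho(u)-\mathcal E_\varrho(\chi_E)\ge\frac12\iint_{X\times X}\zeta(x,y)\big(v(y)-v(x)\big)\mathcal K_\varrho(x,y)\,dx\,dy=-\int_Bv\,h_\varrho\,dx.
\]
We conclude by monotone convergence.
\end{proof}

All the cones considered below have locally finite classical perimeter, so that $P_K(E;B)<+\infty$. For such sets, Lemma \ref{lemCal} and dominated convergence give:

\begin{corollary}\label{corCal}
Let $K$ be admissible and let $\zeta$ be a calibration of $E\subset\R^n$. Assume that the integrals $\int_{|w|>\varrho}\zeta(x,x+w)K(w)\,dw$ are bounded in absolute value by a fixed locally integrable function of $x$, and converge a.e.\ to $h(x)$ as $\varrho\searrow0$.

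If $h\ge0$ a.e.\ in $E$ and $h\le0$ a.e.\ in $E^c$, then
\[
P_K(F;B)\ge P_K(E;B)+\int_{E\Delta F}|h|\,dx\qquad\mbox{whenever } F\setminus B=E\setminus B.
\]
\end{corollary}

\section{Design of the kernel and proof of Theorem \ref{main1}}\label{secFour}

In this section $s\in(0,1)$ is fixed, and constants may depend on it. Until the last step we work in $\R^4$. We write
\[
x=(x',z)\in\R^3\times\R,\qquad r:=|x'|,\qquad q(x):=r^2-z^2,\qquad E:=\{q>0\},
\]
and $[t]^\alpha:=\sgn(t)|t|^\alpha$. Functions of $x$ that depend only on $(r,z)$ are also regarded as functions of these two variables.

\subsection{Lines of a given slope}
For $a>0$, let $\lambda_a$ be the measure on $\R^4\setminus\{0\}$ defined by
\[
\int f\,d\lambda_a:=\fint_{\Sp^2}\int_\R f(t\theta,ta)\,\frac{dt}{|t|^{1+s}}\,d\theta .
\]
Let $K$ be admissible and invariant under $O(3)$, acting on the first three coordinates. Then $K$ is also even in the last coordinate, and the change of variables $w=(t\theta,ta)$ gives
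\begin{equation}\label{disint}
K(w)\,dw=\int_0^{+\infty}\lambda_a\,k(a)\,da,\qquad\mbox{where } k(a):=4\pi K(1,0,0,a).
\end{equation}

The hyperboloids $\{q=\mathrm{const}\}$ define the calibration $\zeta_0(x,y):=\sgn(q(y)-q(x))$ of $E$. Its divergence can be computed in terms of
\begin{equation}\label{defS}
S(r,v):=\frac12\int_{-1}^1|ru-v|^{-s}\,du=\frac{[r+v]^{1-s}+[r-v]^{1-s}}{2(1-s)\,r}.
\end{equation}
Away from $(0,0)$, the function $S$ is positive, continuous, even in $v$ and homogeneous of degree $-s$. It is smooth where $r\ne|v|$.

\begin{lemma}\label{lemHyp}
Let $c_s:=2^{1-s}/s$. For $x\ne0$,
\begin{equation}\label{ha}
h_a(x):=\lim_{\varrho\searrow0}\int_{|w|>\varrho}\zeta_0(x,x+w)\,d\lambda_a(w)=c_s\,[1-a^2]^s\,S(r,az),
\end{equation}
and the truncated integrals are bounded in absolute value by $|h_a(x)|$. Moreover,
\begin{equation}\label{habounds}
\begin{split}
|h_a(x)|&\le C(1+a)^2(1+a^{-s})\qquad\quad\ \mbox{if } |x|=1,\\
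|\partial_rh_a(r,1)|&\le C(1+a)^2(1+|r-a|^{-s})\quad\mbox{if } r\in[\tfrac12,\tfrac32],\ r\ne a.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{qline}
q\big(x+t(\theta,a)\big)=q(x)+2t\ell+(1-a^2)t^2,\qquad\mbox{with }\ell:=x'\cdot\theta-az.
\end{equation}
The values of $\zeta_0$ at $t$ and $-t$ cancel when $|1-a^2|\,|t|<2|\ell|$. When the opposite inequality holds, both are equal to $\sgn(1-a^2)$. Hence the integral in $t$ equals $c_s[1-a^2]^s|\ell|^{-s}$, and truncation can only reduce its absolute value.

For $\theta$ uniformly distributed on $\Sp^2$, the quantity $x'\cdot\theta$ is uniformly distributed on $[-r,r]$. This gives \eqref{ha}. The bounds \eqref{habounds} follow from \eqref{defS} and the properties of $S$ listed above.
\end{proof}

\subsection{Balancing two slopes}
We combine a slope $b\in[\frac12,1]$, to be taken close to $1$, with the slope $2$. Let
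\[
g_b(r,z):=S(r,bz)-\frac{S(1,b)}{S(1,2)}\,S(r,2z)\qquad\mbox{and}\qquad\gamma_b:=\frac{(1-b^2)^s}{3^s}\,\frac{S(1,b)}{S(1,2)}.
\]
Then $g_b=0$ on $\partial E\setminus\{0\}$, and $g_b\to g_1$ uniformly on $\Sp^3$ as $b\nearrow1$. By \eqref{ha},
\begin{equation}\label{Hb}
h_b+\gamma_bh_2=c_s(1-b^2)^s\,g_b.
\end{equation}

\begin{lemma}\label{lemg}
We have $g_1<0$ in $\{r<|z|\}$. Moreover, there exists $\delta\in(0,\frac14)$ such that
\begin{equation}\label{slope}
\partial_rg_b(r,1)\ge\tfrac14|r-b|^{-s}\qquad\mbox{if } |r-1|\le\delta,\quad b\in[1-\delta,1],\quad r\ne b.
\end{equation}
\end{lemma}

\begin{proof}
For $r\in[0,1)$, the function $\sigma(r):=S(r,1)$ is a power series in $r^2$ with positive coefficients. Hence $r\sigma'(r)/\sigma(r)$ is strictly increasing. It follows that
\[
\frac{S(r,1)}{S(r,2)}=2^s\frac{\sigma(r)}{\sigma(r/2)}
\]
is strictly increasing on $[0,1]$, which is the first claim.

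By \eqref{defS}, for $r\in[\frac34,\frac54]$ and $b\in[\frac34,1]$ we have $\partial_rg_b(r,1)=\frac1{2r}|r-b|^{-s}+O(1)$. This gives \eqref{slope} for small $\delta$.
\end{proof}

Thus, for $b$ close to $1$, the function $g_b$ has the sign required by Corollary \ref{corCal} outside $E$ and near $\partial E$. This information does not cover the rest of $E$, where we have to correct $\zeta_0$.

\subsection{Moving curvature along the hyperboloids}
For $x\in E$ let $\xi(x):=z/\sqrt{q(x)}$, which is homogeneous of degree $0$. On the hyperboloid $\{q=1\}$ we have $z=\xi$ and $r=\langle\xi\rangle:=\sqrt{1+\xi^2}$. Define the continuous function
\[
G(\xi):=\langle\xi\rangle\,g_1(\langle\xi\rangle,\xi),
\]
and let $\xi_0>0$ be given by $\langle\xi_0\rangle=(1+\delta)\xi_0$.

Integrating \eqref{slope}, we get $g_1(r,1)\ge\frac14(r-1)^{1-s}$ for $r\in[1,1+\delta]$. Since $\langle\xi\rangle/|\xi|-1$ is comparable to $\xi^{-2}$ for $|\xi|\ge\xi_0$, homogeneity yields
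\begin{equation}\label{Glarge}
G(\xi)\ge c\,|\xi|^{s-1}\qquad\mbox{for }|\xi|\ge\xi_0.
\end{equation}
In particular, $G$ is not integrable at infinity. We can therefore choose nonnegative functions
\[
\psi_1\in C^\infty_c\big((-\xi_0-1,\xi_0+1)\big)\qquad\mbox{and}\qquad\psi_2\in C^\infty_c\big((\xi_0+1,+\infty)\big)
\]
with the same integral $I>0$, such that $G+\psi_1>0$ in $\R$ and $\psi_2\le G/2$ on the support of $\psi_2$. Then
\begin{equation}\label{positive}
G+\psi_1-\psi_2>0\qquad\mbox{in }\R.
\end{equation}
Let $d>0$ be the distance between the two supports, and let $\xi_1$ be such that both are contained in $(-\xi_1,\xi_1)$. The function
\[
A(\xi,\xi'):=\frac{|\xi-\xi'|^{2+s}}{I}\big(\psi_1(\xi)\psi_2(\xi')-\psi_2(\xi)\psi_1(\xi')\big)
\]
is smooth, antisymmetric and compactly supported, and
\begin{equation}\label{divA}
\int_\R\frac{A(\xi,\xi')}{|\xi-\xi'|^{2+s}}\,d\xi'=\psi_1(\xi)-\psi_2(\xi).
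\end{equation}

For $\e>0$ we define a new calibration of $E$ by
\[
\zeta_\e(x,y):=\begin{cases}\sgn\Big(\log\dfrac{q(y)}{q(x)}+\e A\big(\xi(x),\xi(y)\big)\Big)&\mbox{if }x,y\in E,\\[2mm] \zeta_0(x,y)&\mbox{otherwise,}\end{cases}
\]
and we set
\[
D_a^\e(x):=\int(\zeta_\e-\zeta_0)(x,x+w)\,d\lambda_a(w).
\]
This function is homogeneous of degree $-s$. It vanishes unless $x\in E$ and $\xi(x)$ lies in the support of $\psi_1+\psi_2$.

\begin{lemma}\label{lemD}
Let $\e$ be small. Then $D_a^\e(x)$ is continuous in $(x,a)\in\Sp^3\times(0,+\infty)$, and
\begin{equation}\label{Dbound}
\int|\zeta_\e-\zeta_0|(x,x+w)\,d\lambda_a(w)\le Ca^s|x|^{-s}.
\end{equation}
Moreover, if $q(x)=1$, $|\xi|\le\xi_1$, and $b<1$ is close to $1$, then $|D_2^\e(x)|\le C\e$ and
\begin{equation}\label{Dexp}
D_b^\e(x)=\frac{\e}{2\langle\xi\rangle}\Big(b^{1+s}\big(\psi_1(\xi)-\psi_2(\xi)\big)+O(\e)\Big).
\end{equation}
The constants are independent of $\e$, $b$ and $x$.
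\end{lemma}

\begin{proof}
It suffices to consider $q(x)=1$ and $|\xi|\le\xi_1$. Fix $t\ne0$ and let $y:=x+t(\theta,a)$. The last coordinate $\xi+at$ of $y$ does not depend on $\theta$. By \eqref{qline}, $Q:=q(y)$ is uniformly distributed on the interval $J$ with
\[
\mbox{center }\ 1-2ta\xi+(1-a^2)t^2\qquad\mbox{and half-length }\ 2|t|\langle\xi\rangle.
\]

Since $\xi'\partial_{\xi'}A(\xi,\xi')$ is bounded, for small $\e$ the map
\[
(0,+\infty)\ni Q\longmapsto\log Q+\e A\big(\xi,(\xi+at)/\sqrt Q\big)
\]
is strictly increasing. Its unique zero $Q_*$ depends continuously on $(\xi,a,t)$ and satisfies
\[
1-Q_*=\e A(\xi,\xi+at)+O(\e^2).
\]
Also, $Q_*=1$ whenever $A(\xi,\xi+at)=0$. Thus only the range $d\le a|t|\le2\xi_1$ contributes, which proves \eqref{Dbound}.

We have $\zeta_\e-\zeta_0=\sgn(Q-Q_*)-\sgn(Q-1)$, and consequently
\[
D_a^\e(x)=\frac1{2\langle\xi\rangle}\int_{\{d\le a|t|\le2\xi_1\}}\left(\int_{Q_*}^1\chi_J(Q)\,dQ\right)\frac{dt}{|t|^{2+s}}.
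\]
The continuity of $D_a^\e$ and the bound on $D_2^\e$ follow.

Finally, $\langle\xi\rangle-|\xi|$ is bounded below by a positive constant for $|\xi|\le\xi_1$. Hence, if $a=b$ is close to $1$ and $t$ is in the above range, $J$ contains a fixed neighborhood of $1$. For small $\e$ the inner integral is then equal to $1-Q_*$, and \eqref{Dexp} follows from \eqref{divA}.
\end{proof}

We can now calibrate $E$ with respect to the singular measure $\lambda_b+\gamma_b\lambda_2$.

\begin{proposition}\label{propSing}
There exist $b\in(\frac12,1)$ and $\e>0$, as small as required in Lemma \ref{lemD}, such that the functions $H:=h_b+\gamma_bh_2$ and $D:=D_b^\e+\gamma_bD_2^\e$ have the following properties.
\begin{itemize}
\item[(i)] $q\,(H+D)>0$ in $\{q\ne0\}$.
\item[(ii)] There exists $\delta_1\in(0,\frac{1-b}2)$ such that $\partial_rH(r,1)>0$ for $|r-1|\le\delta_1$, and $D_a^\e=0$ in $\{|r-|z||\le\delta_1|z|\}$ for every $a>0$.
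\end{itemize}
\end{proposition}

\begin{proof}
We choose $\e:=2c_s(1-b^2)^s$, so that $H=\e g_b/2$ by \eqref{Hb}, and we let $b\nearrow1$.

By \eqref{slope}, $g_b$ has the sign of $q$ in $\{|r-|z||\le\delta|z|\}$. By Lemma \ref{lemg} and uniform convergence, $g_b<0$ in $\{r\le(1-\delta)|z|\}\setminus\{0\}$. This proves (i) at all points except those of $E$ with $|\xi|\le\xi_1$, since $D$ vanishes elsewhere.

At the remaining points we may assume that $q=1$. Since $\gamma_b\to0$, Lemma \ref{lemD} shows that
\[
\frac{2\langle\xi\rangle}{\e}\,(H+D)\longrightarrow G+\psi_1-\psi_2\qquad\mbox{uniformly for }|\xi|\le\xi_1.
\]
Hence (i) follows from \eqref{positive}. With $b$ now fixed, (ii) holds for small $\delta_1$, by \eqref{slope} and because $|\xi(x)|\to+\infty$ as $x\in E\cap\Sp^3$ approaches $\partial E$.
\end{proof}

\subsection{Affine transformations and proof of Theorem \ref{main1}}
Given $a_0>0$ and $\eta\in(0,1)$, let $e$ be the unit vector in the direction of $(1,0,0,a_0)$, and define
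\[
M:=e\otimes e+\frac1\eta\,(\mathrm{Id}-e\otimes e)\qquad\mbox{and}\qquad K_{a_0,\eta}(w):=N\fint_{O(3)}\frac{dO}{|MOw|^{4+s}}.
\]
This kernel is $O(3)$-invariant and of the form \eqref{affine}. We choose $N>0$ so that the density $k_{a_0,\eta}$ given by \eqref{disint} has integral $1$.

\begin{lemma}\label{lemAff}
For every $\kappa>0$ there exists $C$, depending on $\kappa$ and $a_0$, such that, for small $\eta$,
\[
k_{a_0,\eta}(a)\le C\,\eta^{1+s}(1+a)^{-4}\qquad\mbox{if }|a-a_0|\ge\kappa .
\]
\end{lemma}

\begin{proof}
For $\theta\in\Sp^3$ we have $|M\theta|^2=(\theta\cdot e)^2+\eta^{-2}\operatorname{dist}(\theta,\R e)^2$. Thus $|M\theta|\le\sqrt2$ on a cap around $e$ of measure at least $c\eta^3$. The slopes of the directions in this cap are bounded, so the normalization forces $N\le C\eta^{-3}$.

If $|a-a_0|\ge\kappa$, the directions of slope $a$ stay at a distance at least $c(\kappa,a_0)>0$ from $\R e$. Hence $|MOw|\ge c|w|/\eta$ for $w=(1,0,0,a)$ and all $O\in O(3)$. The claim follows.
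\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let first $n=4$, and fix $b$, $\e$ and $\delta_1$ as in Proposition \ref{propSing}. For $a_0\in\{b,2\}$ put
\[
h_{a_0,\eta}:=\int_0^{+\infty}h_a\,k_{a_0,\eta}(a)\,da\qquad\mbox{and}\qquad D_{a_0,\eta}:=\int_0^{+\infty}D_a^\e\,k_{a_0,\eta}(a)\,da.
\]
We claim that, as $\eta\searrow0$,
\begin{equation}\label{conv}
\begin{split}
&h_{a_0,\eta}\to h_{a_0}\quad\mbox{and}\quad D_{a_0,\eta}\to D^\e_{a_0}\quad\mbox{uniformly on }\Sp^3,\\
&\partial_rh_{a_0,\eta}(r,1)\to\partial_rh_{a_0}(r,1)\quad\mbox{uniformly for }|r-1|\le\delta_1.
\end{split}
\end{equation}
Indeed, the region $|a-a_0|\ge\kappa$ contributes $O(\eta^{1+s})$ to each of the three integrals, by Lemma \ref{lemAff}, \eqref{habounds} and \eqref{Dbound}. The complementary region carries a mass tending to $1$. There, for small $\kappa$, the three integrands are jointly uniformly continuous in $a$ and in the point. For the derivative, this uses that $b$ and $2$ lie outside $[1-\delta_1,1+\delta_1]$. This proves \eqref{conv}.

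Let now
\[
\gamma(\eta):=-\frac{h_{b,\eta}(1,1)}{h_{2,\eta}(1,1)}\qquad\mbox{and}\qquad K:=K_{b,\eta}+\gamma(\eta)K_{2,\eta}.
\]
By \eqref{conv}, $\gamma(\eta)\to\gamma_b>0$, so $K$ has the form \eqref{affine} for small $\eta$. By \eqref{disint} and Lemmata \ref{lemHyp} and \ref{lemD}, the truncated integrals of $\zeta_\e(x,x+w)K(w)$ are bounded by $C_\eta|x|^{-s}$ and converge to
\[
h:=h_{b,\eta}+\gamma(\eta)h_{2,\eta}+D_{b,\eta}+\gamma(\eta)D_{2,\eta}.
\]

In $\{|r-|z||\le\delta_1|z|\}$ the last two terms vanish. There $h$ is even in $z$, we have $h(1,1)=0$, and $\partial_rh(r,1)>0$ for small $\eta$, by \eqref{conv} and Proposition \ref{propSing}(ii). So $h$ has the sign of $q$ in this region. The closure of the rest of $\Sp^3$ is compact and does not meet $\partial E$. On it, $qh>0$ for small $\eta$, by \eqref{conv} and Proposition \ref{propSing}(i).

By homogeneity, $qh>0$ in $\{q\neq0\}$. Corollary \ref{corCal} gives the result for $n=4$.

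If $n>4$, replace each matrix $M$ in \eqref{affine} with $\operatorname{diag}(M,\mathrm{Id}_{n-4})$. Since
\[
\int_{\R^{n-4}}\big(|Mw|^2+|v|^2\big)^{-\frac{n+s}2}\,dv=c_{n,s}\,|Mw|^{-4-s},
\]
integrating the new kernel in the last $n-4$ variables gives $c_{n,s}K$. We apply Lemma \ref{lemCal} with the same $\zeta_\e$, regarded as a function of the first four coordinates, and we truncate the kernel in these coordinates only. The functions $h_\varrho$ are then $c_{n,s}$ times those obtained above, and the same conclusion follows.
\end{proof}

\section{The Simons cone in high dimension and proof of Theorem \ref{main2}}\label{secHigh}

From now on $n=2m$, with $m\ge4$. For $x=(x_1,x_2)\in\R^m\times\R^m$ we set
\[
q(x):=|x_1|^2-|x_2|^2,\qquad\omega(x):=\frac{q(x)}{|x|^2},\qquad p:=m+\frac s2,\qquad\mu:=m-\frac s2.
\]
In this section, constants denoted by $c$, $C$ and $C_0$ are independent of both $m$ and $s$.

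\subsection{Reduction to a hemisphere}
For $\tau\in\R$ and $\Theta\in(0,\pi]$, define
\begin{equation}\label{defk}
k(\tau,\Theta):=\int_{-1}^1\frac{(1-u^2)^{\frac{m-3}2}}{\big(2\cosh\tau-2u\cos(\Theta/2)\big)^{p}}\,du .
\end{equation}
Given $Z$, $Z'\in\Sp^m$, we denote by $\Theta$ their geodesic distance and by $Z_1$, $Z'_1$ their first coordinates. We normalize the measure on $\Sp^m$ so that, in polar coordinates around any point, it is the product of $\sin^{m-1}\Theta\,d\Theta$ and the uniform probability on $\Sp^{m-1}$. In polar coordinates around $Z$,
\begin{equation}\label{height}
Z_1'=Z_1\cos\Theta+\sqrt{1-Z_1^2}\;v\sin\Theta,
\end{equation}
where $v$ is distributed as a coordinate on $\Sp^{m-1}$, that is, with density proportional to $(1-v^2)^{(m-3)/2}$.

The next identity is closely related to the product formula of Dijksma and Koornwinder \cite{DK}. We give a direct proof.

\begin{lemma}\label{lemRed}
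There exists $\kappa_m>0$ such that, if $|x|=R>0$, $Z_1=\omega(x)$ and $\Phi\ge0$ is a Borel function,
\[
\int_{\R^n}\frac{\Phi(|y|,\omega(y))}{|x-y|^{n+s}}\,dy=\frac{\kappa_m}{R^s}\int_\R\int_{\Sp^m}\Phi(Re^\tau,Z_1')\,e^{\mu\tau}k(\tau,\Theta)\,dZ'\,d\tau .
\]
\end{lemma}

\begin{proof}
By scaling and rotating the two factors, we may assume that $x=(e\cos\alpha,e\sin\alpha)$, with $e\in\Sp^{m-1}$ and $\alpha\in[0,\frac\pi2]$. Then $Z_1=\cos2\alpha$. In the orthogonal coordinates
\[
w_1:=y_1\cos\alpha+y_2\sin\alpha,\qquad w_2:=-y_1\sin\alpha+y_2\cos\alpha,
\]
the point $x$ becomes $(e,0)$, and $q(y)=(|w_1|^2-|w_2|^2)\cos2\alpha-2\,w_1\cdot w_2\sin2\alpha$.

Write $w_1=e^\tau\cos(\Theta/2)\,\theta_1$ and $w_2=e^\tau\sin(\Theta/2)\,\theta_2$, with $\theta_1$, $\theta_2\in\Sp^{m-1}$. Then $dy$ is a multiple of $e^{n\tau}\sin^{m-1}\Theta\,d\tau\,d\Theta\,d\theta_1\,d\theta_2$. The variables $u:=e\cdot\theta_1$ and $v:=-\theta_1\cdot\theta_2$ are independent, and each is distributed as a coordinate on $\Sp^{m-1}$. Moreover, $\omega(y)$ equals the right-hand side of \eqref{height}, and
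\[
|x-y|^2=e^\tau\big(2\cosh\tau-2u\cos(\Theta/2)\big).
\]
Integrating in $u$ and using $n-p=\mu$, we obtain the claim.
\end{proof}

\subsection{Estimates on the reduced kernel}
Put $t:=\cos(\Theta/2)$. Differentiating \eqref{defk} and integrating by parts in $u$, we find
\begin{equation}\label{dk}
\partial_tk=\frac{4p(p+1)\,t}{m-1}\int_{-1}^1\frac{(1-u^2)^{\frac{m-1}2}}{(2\cosh\tau-2ut)^{p+2}}\,du .
\end{equation}
In particular, $k$ is strictly decreasing in $\Theta$. We fix $\Theta_0:=2\pi/5$ and split $k=k_1+k_2$, where
\[
k_2(\tau,\Theta):=k\big(\tau,\max\{\Theta,\Theta_0\}\big).
\]
Thus $k_1>0$ for $\Theta<\Theta_0$, and $k_1=0$ otherwise. For $\Theta<\Theta_0$, let
\[
A_\pm(\Theta):=\int_0^{+\infty}e^{\pm\mu\tau}k_1(\tau,\Theta)\,d\tau\qquad\mbox{and}\qquad\beta(\Theta):=\frac{A_+-A_-}{A_++A_-}.
\]
These integrals are finite because $p>\mu$. The quantity $\beta$ measures the excess of outward jumps over inward jumps.

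\begin{lemma}\label{lemBeta}
If $m$ is large, then $\beta(\Theta)\ge\sin\Theta$ for all $\Theta\in(0,\Theta_0)$ and $s\in(0,1)$. Moreover, $\beta\to1$ as $m\to+\infty$, uniformly for $\Theta\in[\frac14,\Theta_0)$ and $s\in(0,1)$.
\end{lemma}

\begin{proof}
The function $k_1(\tau,\Theta)$ is the integral of \eqref{dk} over $t\in(\cos(\Theta_0/2),\cos(\Theta/2))$. Hence it is decreasing in $\tau\ge0$. For $t$ in this interval and $0\le\tau\le\Theta/\sqrt m$,
\[
\frac{2\cosh\tau-2ut}{2-2ut}\le1+\frac{\cosh\tau-1}{1-\cos(\Theta/2)}\le1+\frac Cm,
\]
and so $k_1(\tau,\Theta)\ge c\,k_1(0,\Theta)$. It follows that the probability measure on $(0,+\infty)$ proportional to $k_1\,d\tau$ has density at most $C_0\sqrt m/\Theta$. It therefore gives mass at most $C_0m^{-1/4}$ to the interval $(0,\Theta m^{-3/4})$.

Since $\cosh(\mu\tau)$ is increasing, the same bound on the mass holds for the probability measure proportional to $\cosh(\mu\tau)k_1\,d\tau$. The mean of $\tanh(\mu\tau)$ for the latter measure is $\beta$. As $\mu\ge m/2$, we get
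\[
\beta(\Theta)\ge\big(1-C_0m^{-1/4}\big)\tanh\big(m^{1/4}\Theta/2\big).
\]
For large $m$, the right-hand side is at least $\Theta$ on $(0,\frac14]$. It tends to $1$ uniformly on $[\frac14,\Theta_0)$, where $\sin\Theta\le\sin\Theta_0<1$.
\end{proof}

\begin{lemma}\label{lemMass}
If $m$ is large, then, for all $s\in(0,1)$,
\[
\int_{\pi/8}^{\pi/6}A_+(\Theta)\sin^{m-1}\Theta\,d\Theta\ \ge\ 4\int_\R k(\tau,\Theta_0)\,d\tau .
\]
\end{lemma}

\begin{proof}
For $t\in(0,1)$ we have
\[
2\cosh\tau-2ut\ge(2-2|u|t)\cosh\tau\qquad\mbox{and}\qquad\sqrt{1-u^2}\,\sqrt{1-t^2}\le1-|u|t.
\]
Inserting these inequalities in \eqref{defk}, we obtain
\begin{equation}\label{kup}
k(\tau,\Theta_0)\le C\,\big(2\sin(\pi/5)\big)^{-m}(\cosh\tau)^{-p}.
\end{equation}

Let now $\Theta\in[\frac\pi8,\frac\pi6]$ and $t:=\cos(\Theta/2)$. If $\tau\in(0,\frac1m)$ and $u\in(t-\frac1m,t)$, then
\[
1-u^2\ge1-t^2\qquad\mbox{and}\qquad2\cosh\tau-2ut\le2(1-t^2)\Big(1+\frac Cm\Big).
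\]
Hence $k(\tau,\Theta)\ge cm^{-1}(2\sin(\Theta/2))^{-m}$ for $\tau\in(0,\frac1m)$. By \eqref{kup}, the same bound holds for $k_1$ when $m$ is large, with a smaller $c$. Therefore
\[
A_+(\Theta)\sin^{m-1}\Theta\ge cm^{-2}\cos^m(\Theta/2)\ge cm^{-2}\cos^m(\pi/12).
\]
Since $2\sin(\pi/5)\cos(\pi/12)>1$, the claim follows from \eqref{kup}.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $F$ coincide with $\mathcal C_m$ outside a ball $B_{R_0}$, and let $\bar u$ be the average of $\chi_F$ over the group $O(m)\times O(m)$. By convexity, the energy of $\bar u$ does not exceed $P_s(F;B_{R_0})$. We can write $\bar u(x)=U(|x|,\omega(x))$, with $U$ taking values in $[0,1]$.

The distribution of $\omega$ on $\Sp^{n-1}$ is the same as that of $Z_1$ on $\Sp^m$. By Lemma \ref{lemRed}, the energy of $\bar u$ is therefore a fixed multiple of the energy of $U(R,Z_1)$ in the space $X:=(0,+\infty)\times\Sp^m$. Here the measure is $R^{n-1}dR\,dZ$, the set $B$ is $\{R<R_0\}$, and the kernel is
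\[
(RR')^{-p}\,k(\tau,\Theta),\qquad\mbox{with }\tau:=\log(R'/R).
\]
The cone corresponds to $\{Z_1>0\}$.

We apply Lemma \ref{lemCal} separately to the parts of the kernel given by $k_1$ and $k_2$. We truncate $k_1$ to $\{\Theta>\varrho\}$, with $\varrho<\pi/8$, while $k_2$ needs no truncation. Setting $V(\Theta):=\sqrt{A_-/A_+}\in(0,1)$, we use for the two parts the calibrations
\[
\zeta_1:=\sgn\big(Z_1'-V(\Theta)^{\sgn\tau}Z_1\big)\qquad\mbox{and}\qquad\zeta_2:=\sgn\big(Z_1'-e^{-\mu\tau}Z_1\big).
\]
For $\Theta\ge\Theta_0$, where $k_1=0$, we put $V:=1$. Both functions are antisymmetric, because exchanging the two points changes the sign of $\tau$ and preserves $\Theta$.

The corresponding functions in Lemma \ref{lemCal} have the form $R^{-s}h_{1,\varrho}(Z_1)$ and $R^{-s}h_2(Z_1)$, and they are odd in $Z_1$. It thus suffices to prove that
\begin{equation}\label{goal}
h_{1,\varrho}(Z_1)+h_2(Z_1)\ge0\qquad\mbox{for }Z_1\in(0,1).
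\end{equation}

We start with $h_2$. Since $k_2$ is nonincreasing in $\Theta$, reflection across the equator shows that
\[
\int_{\Sp^m}\sgn(Z_1')\,k_2(\tau,\Theta)\,dZ'\ge0.
\]
The function $\zeta_2$ differs from $\sgn(Z_1')$ only on the strip $\{0\le Z_1'\le e^{-\mu\tau}Z_1\}$. With our normalization, this strip has measure at most $e^{-\mu\tau}Z_1$. Multiplying by $e^{\mu\tau}$ and integrating in $\tau$, we obtain
\begin{equation}\label{loss}
h_2(Z_1)\ge-2Z_1\int_\R k(\tau,\Theta_0)\,d\tau .
\end{equation}

We now turn to $h_{1,\varrho}$. Let $\Psi(y)$ be the mean of $\sgn(y+v)$, with $v$ as in \eqref{height}. The function $\Psi$ is odd and nondecreasing, it is concave on $[0,+\infty)$, and $\Psi(1)=1$. Put
\[
L:=\frac{Z_1}{\sqrt{1-Z_1^2}},\qquad y_+:=\frac{\cos\Theta-V}{\sin\Theta},\qquad y_-:=\frac{V^{-1}-\cos\Theta}{\sin\Theta}.
\]
By \eqref{height},
\[
h_{1,\varrho}(Z_1)=\int_\varrho^{\Theta_0}T(\Theta)\sin^{m-1}\Theta\,d\Theta,\qquad\mbox{where } T:=A_+\Psi(Ly_+)-A_-\Psi(Ly_-).
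\]

The inequality $\beta\ge\sin\Theta$ of Lemma \ref{lemBeta} is equivalent to
\begin{equation}\label{balance}
(A_++A_-)\cos\Theta\ge2\sqrt{A_+A_-}.
\end{equation}
It gives $\cos\Theta\ge2V/(1+V^2)>V$, so that $y_+>0$. Also $y_-\ge y_+$, because $V+V^{-1}\ge2$. By concavity, $\Psi(Ly_-)\le\frac{y_-}{y_+}\Psi(Ly_+)$, and thus
\[
T\ge\frac{\Psi(Ly_+)}{y_+}\,\big(A_+y_+-A_-y_-\big)=\frac{\Psi(Ly_+)}{y_+}\cdot\frac{(A_++A_-)\cos\Theta-2\sqrt{A_+A_-}}{\sin\Theta}\ge0,
\]
where the last inequality is \eqref{balance}.

For $\Theta\in[\frac\pi8,\frac\pi6]$ we can do better. Since $V^2=(1-\beta)/(1+\beta)$, Lemma \ref{lemBeta} gives $V\le\frac14$ for large $m$. Then $y_+\ge1$ and
\[
\frac{A_-y_-}{A_+y_+}\le\frac V{\cos\Theta-V}\le\frac12.
\]
Moreover $\Psi(Ly_+)\ge\Psi(Z_1)\ge Z_1$, by monotonicity and concavity. Hence $T\ge\frac12A_+Z_1$ in this range, and
\[
h_{1,\varrho}(Z_1)\ge\frac{Z_1}2\int_{\pi/8}^{\pi/6}A_+(\Theta)\sin^{m-1}\Theta\,d\Theta .
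\]
This, \eqref{loss} and Lemma \ref{lemMass} prove \eqref{goal}. All the conditions imposed on $m$ are independent of $s$.
\end{proof}

\section{The limit $s\nearrow1$ and proof of Theorem \ref{main3}}\label{secLim}

We keep the notation of Section \ref{secHigh}, but constants may now depend on $m$. Let
\[
\varphi(x):=|x|^{b}\,\omega(x),\qquad\mbox{with } b:=\tfrac72.
\]
We first record a classical computation, of the type used in \cite{DP}.

\begin{lemma}\label{lemLoc}
If $n\ge8$, then $\nabla\varphi\ne0$ away from the origin. Moreover, on $\Sp^{n-1}$, the function $\mathcal H:=\operatorname{div}(\nabla\varphi/|\nabla\varphi|)$ equals $\omega$ times a positive continuous function.
\end{lemma}

\begin{proof}
On $\Sp^{n-1}$ we have $\Delta_{\Sp^{n-1}}\omega=-2n\omega$ and $|\nabla_{\Sp^{n-1}}\omega|^2=4(1-\omega^2)$. Hence
\[
|\nabla\varphi|^2=W:=4+(b^2-4)\omega^2\ge4
\]
and
\[
\mathcal H=\frac{\omega}{W^{3/2}}\Big(\big((n-1)b-2n\big)W-4(b^2-4)(1-\omega^2)\Big).
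\]
The expression in parentheses is at least $4\big((n-1)b-2n-b^2+4\big)=6n-47>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Theorem \ref{main2}, only finitely many values of $m$ remain, so we may fix $m\ge4$. We use the calibration $\sgn(\varphi(y)-\varphi(x))$ of $\mathcal C_m$, and we set
\begin{equation}\label{hs}
\mathcal H_s(x):=\lim_{\varrho\searrow0}\int_{|y-x|>\varrho}\frac{\sgn(\varphi(y)-\varphi(x))}{|x-y|^{n+s}}\,dy .
\end{equation}
This function is homogeneous of degree $-s$ and invariant under $O(m)\times O(m)$. It changes sign when $x_1$ and $x_2$ are exchanged. Therefore it vanishes on $\{\omega=0\}$, as does $\mathcal H$.

By Lemma \ref{lemConv} below, the Lipschitz constant of $(1-s)\mathcal H_s-c_n\mathcal H$ on $\Sp^{n-1}$ tends to $0$ as $s\nearrow1$. On the sphere, the distance from $\{\omega=0\}$ is at most $C|\omega|$. Thus
\[
\big|(1-s)\mathcal H_s-c_n\mathcal H\big|\le o(1)\,|\omega|\qquad\mbox{on }\Sp^{n-1}.
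\]
By Lemma \ref{lemLoc}, $\mathcal H_s$ has the sign of $\omega$ when $s$ is close to $1$. Corollary \ref{corCal} concludes the proof.
\end{proof}

\appendix

\section{Convergence of the nonlocal curvature in the Lipschitz norm}\label{app}

The convergence of the nonlocal mean curvature to the classical one is well known, see e.g.\ \cite{CV}. We need it in a stronger norm, for a family of level sets one of which is singular.

\begin{lemma}\label{lemConv}
Let $n\ge8$ and $s\in[\frac12,1)$. The limit in \eqref{hs} exists for $x\ne0$, and the truncated integrals are bounded by $C(s)|x|^{-s}$. Moreover, there exists $c_n>0$ such that $(1-s)\mathcal H_s\to c_n\mathcal H$ in the Lipschitz norm on $\Sp^{n-1}$ as $s\nearrow1$.
\end{lemma}

\begin{proof}
By scaling and compactness, we may let $x$ vary in a small open subset of $\Sp^{n-1}$. We choose orthonormal coordinates $y-x=(w',w_n)$, depending smoothly on $x$, whose last axis has the direction of $\nabla\varphi(x)$. There exists $\delta>0$ such that
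\[
\sgn(\varphi(y)-\varphi(x))=\sgn\big(w_n-f(x,w')\big)\qquad\mbox{for }|w|<\delta.
\]
Here $f$ is smooth, it vanishes to second order at $w'=0$, and $\Delta_{w'}f(x,0)=-\mathcal H(x)$. Let $\chi$ be a smooth cutoff on $[0,+\infty)$, with values in $[0,1]$, equal to $1$ near $0$ and supported in $[0,\delta)$. We split the integral in \eqref{hs} by means of the factors $\chi(|w|)$ and $1-\chi(|w|)$.

In the first part we can subtract $\sgn(w_n)$, whose truncated integrals vanish. Write $w'=t\theta$ and $f(x,t\theta)=t^2g(x,\theta,t)$, with $g$ smooth. The first part then becomes the absolutely convergent integral
\[
-2\int_{\{|w'|<\delta\}}\int_0^{f(x,w')}\frac{\chi(|w|)}{|w|^{n+s}}\,dw_n\,dw'=-2\int_0^\delta\Gamma_s(x,t)\,\frac{dt}{t^s},
\]
where
\[
\Gamma_s(x,t):=\int_{\Sp^{n-2}}\int_0^1\frac{g\;\chi\big(t\sqrt{1+t^2g^2u^2}\big)}{(1+t^2g^2u^2)^{\frac{n+s}2}}\,du\,d\theta .
\]
The same expression with $|g|$ in place of $g$ bounds the truncated integrals. The functions $\Gamma_s$ are bounded in $C^2$, uniformly in $s$, and
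\[
-2\Gamma_s(x,0)=-\int_{\Sp^{n-2}}D^2_{w'}f(x,0)\,\theta\cdot\theta\,d\theta=c_n\mathcal H(x).
\]
Hence $(1-s)$ times the first part converges to $c_n\mathcal H$ in $C^1$.

The second part equals $\Lambda_s(x,\varphi(x))$, where
\[
\Lambda_s(x,\ell):=\int_{\R^n}\sgn(\varphi(y)-\ell)\,\frac{1-\chi(|x-y|)}{|x-y|^{n+s}}\,dy .
\]
This function is bounded and Lipschitz in $x$, uniformly in $\ell$ and $s$. Since $\nabla\varphi\neq0$ away from the origin, scaling gives
\[
\big|\{y:\ 2^j\le|y|<2^{j+1},\ \ell\le\varphi(y)\le\ell'\}\big|\le C\,2^{j(n-b)}(\ell'-\ell)
\]
for all $j\in\mathbb Z$ and $\ell<\ell'$. The series $\sum_j2^{j(n-b)}(1+2^j)^{-n}$ converges, so $\Lambda_s$ is also Lipschitz in $\ell$, uniformly in $s$. Therefore $(1-s)$ times the second part tends to $0$ in the Lipschitz norm.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADPSV} D. Arcoya, S. Dipierro, E. Proietti Lippi, C. Sportelli and E. Valdinoci, \emph{Nonlocal operators in divergence form and existence theory for integrable data}, arXiv preprint (2025).

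\bibitem{BDGG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.

\bibitem{Cabre} X. Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020), 1979--1995.

\bibitem{CCS} X. Cabr\'e, E. Cinti and J. Serra, \emph{Stable $s$-minimal cones in $\R^3$ are flat for $s\sim1$}, J. Reine Angew. Math. 764 (2020), 157--180.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

\bibitem{CV} L. Caffarelli and E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. 248 (2013), 843--871.

\bibitem{CDSV} H. Chan, S. Dipierro, J. Serra and E. Valdinoci, \emph{Nonlocal approximation of minimal surfaces: optimal estimates from stability}, arXiv:2308.06328.

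\bibitem{CSV} E. Cinti, J. Serra and E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019), 447--504.

\bibitem{DDW} J. D\'avila, M. del Pino and J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018), 111--175.

\bibitem{DP} G. De Philippis and E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009), 233--241.

\bibitem{DK} A. Dijksma and T. H. Koornwinder, \emph{Spherical harmonics and the product of two Jacobi polynomials}, Indag. Math. 33 (1971), 191--196.

\bibitem{FS} J.-C. Felipe-Navarro and T. Sanz-Perela, \emph{Uniqueness and stability of the saddle-shaped solution to the fractional Allen--Cahn equation}, Rev. Mat. Iberoam. 36 (2020), 1887--1916.

\bibitem{Ludwig} M. Ludwig, \emph{Anisotropic fractional perimeters}, J. Differential Geom. 96 (2014), 77--93.

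\bibitem{MY} C. Mooney and Y. Yang, \emph{A proof by foliation that Lawson's cones are $A_\Phi$-minimizing}, Discrete Contin. Dyn. Syst. 41 (2021), 5291--5302.

\bibitem{Morgan} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. 289 (1991), 341--354.

\bibitem{Pagliari} V. Pagliari, \emph{Halfspaces minimise nonlocal perimeter: a proof via calibrations}, Ann. Mat. Pura Appl. 199 (2020), 1685--1696.

\bibitem{SV} O. Savin and E. Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension $2$}, Calc. Var. Partial Differential Equations 48 (2013), 33--39.

\end{thebibliography}

\end{document}
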